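# Class group L-functions: low-lying zeros and murmurations up to support 5/2

Claude

*Autonomous unpublished manuscript*

**Abstract.** Assuming GRH, we prove the Katz–Sarnak density conjecture for class group L-functions of imaginary quadratic fields, averaged over the discriminant, for Fourier support in $(-5/2,5/2)$. Fouvry and Iwaniec obtained $(-4/3,4/3)$. It follows that at least 96% of these L-functions are nonzero at the central point. We also show that Wang's murmuration law for conductors of size $X$ persists for primes up to $X^{5/2-\eta}$. The main new ingredient is a bound for sums of Kloosterman sums over square moduli.

## 1. Results

Let $\mathcal D$ be the set of squarefree $D>3$ with $D\equiv3\pmod4$, and let $h_D$ be the class number of discriminant $-D$. For a class group character $\psi$, the function $L(s,\psi)=\sum\lambda_\psi(n)n^{-s}$ has conductor $D$ and root number $+1$. Fix a nonzero $\Phi\ge0$ in $C_c^\infty(0,\infty)$ and $\alpha\in\{0,1\}$. Put

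$$\langle a\rangle_X=\frac{\sum_{D\in\mathcal D}\Phi(D/X)\,h_D^{\alpha-1}\sum_{\psi\ne1}a(\psi)}{\sum_{D\in\mathcal D}\Phi(D/X)\,h_D^{\alpha-1}(h_D-1)}.$$

Thus $\alpha=1$ weights characters equally, as in Wang [Wa], while $\alpha=0$ weights fields equally.

### Previous work

Katz and Sarnak [KS] predict symplectic statistics for the low-lying zeros of this family. A murmuration describes the transition in that prediction at Fourier support $1$. The following are the best results I know; I could not carry out a literature search.

- Fouvry and Iwaniec [FI] proved the prediction under GRH for support in $(-1,1)$ for a single field, and in $(-4/3,4/3)$ after averaging over $D$. With the Fejér kernel, the latter gives a nonvanishing proportion of $55/64$.
- Wang [Wa] computed the murmuration density. His formula is unconditional, holds for individual primes, and reaches about $p=X^{1.0077}$.
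- For the symplectic family of quadratic Dirichlet L-functions, Özlük and Snyder [OS] reached support $(-2,2)$ under GRH. Support beyond $2$ is known for a unitary family [DPR] and an orthogonal family [BCL]. I know no earlier such result for a symplectic family over a number field.

### New results

Throughout, **GRH** means the Riemann hypothesis for Dirichlet L-functions and for the standard L-functions of all holomorphic and Maass newforms. We do not assume the Ramanujan or Selberg conjectures.

**Theorem 1.** *Assume GRH. Let $\phi$ be an even Schwartz function with $\operatorname{supp}\hat\phi\subset(-5/2,5/2)$. As $\frac12+i\gamma$ runs over the nontrivial zeros of $L(s,\psi)$,*

$$\Big\langle\sum_\gamma\phi\Big(\frac{\gamma\log X}{2\pi}\Big)\Big\rangle_X=\int_{\mathbb R}\phi(x)\Big(1-\frac{\sin2\pi x}{2\pi x}\Big)dx+O\Big(\frac{\log\log X}{\log X}\Big).$$

**Corollary 2.** *Assume GRH. Then $L(\frac12,\psi)\ne0$ for a proportion at least $\frac{24}{25}-o(1)$ of the pairs $(D,\psi)$ with $D\in\mathcal D$, $D\le X$.*

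Define

$$\mathfrak m(\xi)=\sum_{1\le y<2\sqrt\xi}\Big(1-\frac{y^2}{4\xi}\Big)^{-1/2}-\pi\sqrt\xi,\qquad \mathfrak m_q(\xi)=\sum_{j\mid q}\mu(j)\,\mathfrak m(\xi/j^2).$$

Let $\vartheta$ be multiplicative, with $\vartheta(2)=\frac12$ and $\vartheta(\ell)=\ell^2/(\ell^3+\ell^2-1)$ for odd primes $\ell$. Put

$$\mathfrak M_0=\mathfrak m,\qquad \mathfrak M_1=\sum_{q\ge1}\frac{\mu(q)\vartheta(q)}{\varphi(q)}\mathfrak m_q,\qquad \mathcal M_\Phi(\xi)=\frac{\int\Phi(x)x^{\alpha/2}\mathfrak M_\alpha(\xi/x)\,dx}{\int\Phi(x)x^{\alpha/2}dx}.$$

Comparing Euler factors shows that $\mathfrak M_1$ is Wang's density.

**Theorem 3.** *Assume GRH. For each $\eta>0$ there is $\delta>0$ such that, for $V\in C_c^\infty(0,\infty)$ and uniformly for $1\le P\le X^{5/2-\eta}$,*

$$\sum_pV(p/P)\log p\,\big\langle\sqrt p\,\lambda_\psi(p)\big\rangle_X=\int V(t/P)\,\mathcal M_\Phi(t/X)\,dt+O(PX^{-\delta}).$$

*Moreover $\mathcal M_\Phi(\xi)\ll\sqrt\xi$ for $\xi\le1$, and $\mathcal M_\Phi(\xi)=-\frac12+O(\xi^{-1/3})$ for $\xi\ge1$.*

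### Method

We must count solutions of $4p=x^2+Dy^2$. Poisson summation produces Kloosterman sums to moduli $y^2$, and treating each $y$ separately under GRH stops at $P=X^2$.

To obtain cancellation over $y$, we express the indicator of the squares near $U^2$ exactly in terms of quadratic characters of conductor up to about $U$. Each resulting sum of Kloosterman sums is then handled by the Kuznetsov formula with nebentypus.

The square detector comes from Zagier's L-function [Za], whose functional equation was used for other purposes in [SY]. Treating twists in the modulus by a nebentypus follows [BM] and [Dr]. Combining Kuznetsov with GRH, and shifting contours in the Eisenstein term, follows [BCL]. A different link between dihedral forms and Kloosterman sums appears in [Ve].

## 2. Conventions

A *test function* is smooth and supported in a fixed compact subset of $(0,\infty)^n$. Implied constants may depend on $\varepsilon$, on that compact set, and linearly on a $C^j$ norm of each test function. We write $\tilde V$ for the Mellin transform, $\chi_d$ for the Kronecker symbol, and $\operatorname{rad}n$ for the product of the primes dividing $n$. Put

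$$S_\chi(m,n;c)=\sum_{a\bmod c}^{*}\chi(a)\,e\Big(\frac{ma+n\bar a}{c}\Big).$$

We use these standard consequences of GRH [IK, Ch. 5].

**(G1)** Let $\lambda(p)$ be the coefficients of a Dirichlet character, a ring class character, or a twisted newform. Let $\mathfrak q$ bound the moduli, level and archimedean parameters. For real $t$,

$$\sum_p\lambda(p)p^{it}V(p/P)\log p=\delta_\lambda\tilde V(1+it)P^{1+it}+O\big(P^{1/2}(P\mathfrak q(1+|t|))^\varepsilon\big),$$

where $\delta_\lambda=1$ for a principal character and $\delta_\lambda=0$ otherwise. For Maass forms, prime squares are removed by the Rankin–Selberg bound [DFI, §19], and higher powers by the Kim–Sarnak exponent $7/64$ [Ki].

**(G2)** For $\chi$ mod $q$, we have $1/L(s,\chi)\ll(q(1+|s|))^\varepsilon$ when $\Re s\ge\frac12+\varepsilon$. Also $\sum_{n\le x}\mu(n)\chi(n)\ll x^{1/2}(qx)^\varepsilon$, and the same bound holds for $\sum_{n\le x}\chi(n)$ if $\chi$ is nonprincipal.

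We also use Gauss's evaluation. For $a>0$ with $(a,q)=1$,

$$G(a;q):=\sum_{x\bmod q}e(ax^2/q)=\sqrt q\sum_{\pm:\ \pm q\equiv0,1\ (4)}\sqrt{\pm1}\,\Big(\frac{\pm q}{a}\Big).\tag{2.1}$$

## 3. Detecting squares

**Lemma 4.** *There is a smooth function $\Delta$ on $(0,\infty)$, with $x^i\Delta^{(i)}(x)\ll_{i,A}(1+x)^{-A}$, such that for every $n\ge1$,*

$$1_{n=\square}=\frac1{\sqrt n}\sum_d\ \sum_{jw^2\mid n}\mu(j)\chi_d(j)\,w\,\chi_d\Big(\frac n{jw^2}\Big)\Delta\Big(\frac{|d|j^2w^2}{\sqrt n}\Big).$$

*Here $d$ runs over fundamental discriminants of both signs, including $1$.*

*Proof.* Let $A_q(n)=q^{-1}\sum^*_{a\bmod q}G(a;q)e(-an/q)$. Then $\sum_{q\mid m}A_q(n)$ counts the square roots of $n$ modulo $m$. Hence

$$\mathcal L(s)=\zeta(2s)\sum_qA_q(n)q^{-s}$$

is Zagier's L-function of discriminant $4n$. By [Za, Prop. 3], it is entire unless $n$ is a square, in which case it has a simple pole at $s=1$ with residue $1$. Moreover $\Lambda(s)=(4n/\pi)^{s/2}\Gamma(s/2)\mathcal L(s)$ satisfies $\Lambda(s)=\Lambda(1-s)$.

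Let $I=\frac1{2\pi i}\int_{(2)}\Lambda(s)(s-\frac12)e^{s(s-1)}ds$. The integrand is odd under $s\mapsto1-s$, and its residues at $0$ and $1$ both equal $\sqrt n\,1_{n=\square}$. Shifting to $\Re s=-1$ gives $I=\sqrt n\,1_{n=\square}$.

Termwise integration gives $I=\sum_qA_q(n)\Delta(q/\sqrt n)$, where

$$\Delta(x)=\frac1{2\pi i}\int_{(2)}(2/\sqrt\pi)^s\,\Gamma(s/2)\zeta(2s)(s-\tfrac12)e^{s(s-1)}x^{-s}ds.$$

The only pole in $\Re s\ge-\frac12$ is a simple one at $0$, which gives the bounds for $\Delta$.

Finally, insert (2.1) into $A_q(n)$ and write $\pm q=dm^2$. The formula for the Gauss sum of an induced character [Mi, Lemma 3.1.3] yields

$$A_q(n)=\sum_{|d|m^2=q}\frac1m\sum_{bj=m^2,\ b\mid n}b\,\mu(j)\chi_d(j)\chi_d(n/b).$$

Since $j$ is squarefree, $m=jw$ and $b=jw^2$. ∎

## 4. Twisted sums of Kloosterman sums

### 4.1 The Kuznetsov formula

Let $N=N_1N_2$ with $(N_1,N_2)=1$. Let $\omega=\omega_1\omega_2$ with $\omega_i$ a character mod $N_i$, and write $\omega(-1)=(-1)^\kappa$ with $\kappa\in\{0,1\}$.

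Let $f$ run over the following forms for $(\Gamma_0(N),\omega)$:

- an orthonormal basis of weight $\kappa$ Maass cusp forms, with parameter $t=t_f$;
- the weight $\kappa$ Eisenstein series at $s=\frac12+it$;
- orthonormal bases of holomorphic cusp forms of weights $k\ge2$, $k\equiv\kappa\ (2)$, multiplied by $y^{k/2}$. For these we put $t_f=k$.

By [Ki], $|\Im t_f|\le7/64$. Write the $n$-th Fourier term, for $n\ge1$, as $n^{-1/2}\rho_f(n)W_f(4\pi ny)e(nx)$. Here $W_f=W_{\kappa/2,it}$ in the first two cases and $W_f(y)=y^{k/2}e^{-y/2}$ in the third.

Let $\int df$ denote the sum over cusp forms plus $\frac1{4\pi}\sum_E\int dt$, with each $f$ weighted by

$$\varpi_f=\pi^{-1}\Gamma(\tfrac{1+\kappa}2+it)\Gamma(\tfrac{1+\kappa}2-it),\qquad\text{respectively}\qquad\varpi_f=\Gamma(k).$$

Choose $\sigma_0\in SL_2(\mathbb Z)$ congruent to the identity mod $N_1$ and to $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ mod $N_2$. Put $\sigma=\sigma_0\operatorname{diag}(N_2^{1/2},N_2^{-1/2})$. This is an Atkin–Lehner matrix, and $f\mapsto f'=f|\sigma$ is an isometry onto the forms with character $\omega_1\bar\omega_2$.

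The coset $\Gamma_0(N)\sigma_0$ consists of the matrices whose bottom row $(c,d)$ has $N_1\mid c$ and $N_2\mid d$. The $\Gamma_0(N)$-factor of such a matrix has character value $\omega_1(d)\omega_2(c)$. So the Kuznetsov formula [Dr, §4.1] for the cusps $\infty$ and $\sigma\infty$ reads, for $K\in C_c^\infty(0,\infty)$,

$$\sum_{N_1\mid c}\frac{\bar\omega_2(c)S_{\omega_1}(m,n\bar N_2;c)}{c\sqrt{N_2}}K\Big(\frac{4\pi\sqrt{mn}}{c\sqrt{N_2}}\Big)=\int\hat K(f)\,\overline{\rho_f(m)}\rho_{f'}(n)\,df.\tag{4.1}$$

Here $\hat K(f)=\int\mathcal J_f(z)K(z)\,dz/z$. In weight $0$, in weight $1$, and in the holomorphic case, $\mathcal J_f$ is respectively

$$2\pi i\,\frac{J_{2it}-J_{-2it}}{\sinh\pi t},\qquad2\pi i\,\frac{J_{2it}+J_{-2it}}{\cosh\pi t},\qquad4i^kJ_{k-1}.$$

The numerical constants play no role.

**Lemma 5.** *Let $K(z)=e^{\pm iz}V_1(z/Z)$, with $V_1$ a test function and $Z>0$. Then*

$$\hat K(f)\ll Z^{-1/2}\Big(1+\frac{|t_f|^2}{1+Z}\Big)^{-2}.$$

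*For the first two kernels, $\hat K$ is holomorphic in $t$ and satisfies this bound in every fixed strip $|\Im t|\le\theta<\frac14$.*

*Proof.* By the Mehler–Sonine formula, the first two kernels are constant multiples of

$$\int_0^\infty\cos(z\cosh x)\cos(2tx)\,dx\qquad\text{and}\qquad\int_0^\infty\sin(z\cosh x)\cos(2tx)\,dx.$$

The second derivative test bounds the part over $[j,j+1]$ by $O(e^{2\theta j}(ze^j)^{-1/2})$. So these kernels are $O(z^{-1/2})$.

We have $J_{k-1}(z)\ll z^{-1/2}$ for $z\ge2k$, and $|J_{k-1}|\le1$ always. So the third kernel is $\ll z^{-1/2}(1+k^2/(1+z))$.

The operator $\mathcal B=(z\partial_z)^2+z^2$ is symmetric for $dz/z$, and $\mathcal BJ_\nu=\nu^2J_\nu$. In $\mathcal BK$ the terms of order $z^2$ cancel, so $\mathcal BK/(1+Z)$ has the same form as $K$. Apply $\mathcal B$ three times when $|t_f|^2>1+Z$. ∎

### 4.2 A large sieve inequality uniform in the character

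**Lemma 6.** *For $T\ge1$, with an absolute implied constant,*

$$\int_{|t_f|\le T}\Big|\sum_{n\le L}a_n\rho_f(n)\Big|^2df\ll T^2(1+L/N)\|a\|_2^2.$$

*Proof.* For $w$ supported in $[1,\infty)$, form the Poincaré series, of a given weight and character $\omega$, attached to

$$\sum_{n\le L}n^{-1/2}\,\overline{a_nw(4\pi ny)}\,e(nx).$$

This function is supported in $y\ge1/(4\pi L)$. By [Iw, Lemma 2.10], only $O(1+L/N)$ terms of the Poincaré series are nonzero at any point. Cauchy's inequality, unfolding and Bessel's inequality give, over the forms of that weight,

$$\int\Big|\sum a_n\rho_f(n)\Big|^2\Big|\int W_fw\frac{dy}{y^2}\Big|^2\frac{df}{\varpi_f}\ll\Big(1+\frac LN\Big)\|a\|_2^2\int|w|^2\frac{dy}{y^2}.$$

It suffices to cover the parameters by $O(T)$ sets, on each of which a single $w$ satisfies

$$\Big|\int W_fw\frac{dy}{y^2}\Big|^2\gg\frac{\varpi_f}{1+|t_f|}\int|w|^2\frac{dy}{y^2}.$$

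For holomorphic weight $k$, take $w=W_f1_{[1,\infty)}$. Both integrals are then $\asymp\Gamma(k-1)$. For bounded $t$, finitely many $w$ suffice, by continuity and compactness.

For large real $|t|$ and $1\le y\le2$,

$$W_{\kappa/2,it}(y)=\sum_\pm\frac{\Gamma(\mp2it)}{\Gamma(\frac{1-\kappa}2\mp it)}\,y^{1/2\pm it}\big(1+O(1/|t|)\big).$$

Both gamma quotients have squared modulus $\asymp\varpi_f/|t|$. For $|t-t_0|\le1$, take $w=y^{1/2-it_0}w_0(y)$ with $w_0\ge0$ a fixed bump on $[1,2]$. The plus term gives the required lower bound, and the minus term is smaller by a factor $O(1/|t|)$. ∎

### 4.3 Eisenstein series

We use a basis indexed by characters (compare [Yo]). Let $g\mid N$, $\delta=(g,N/g)$ and $N^\flat=N\varphi(\delta)/\delta$. Take $\chi_1$ mod $N/g$ and $\chi_2$ mod $g$, not necessarily primitive, with $\chi_1\bar\chi_2=\omega$. Set

$$E(z,s)=\frac{g^s}{2\sqrt{N^\flat}}\sum_{(c,d)=1}\frac{\chi_1(c)\chi_2(d)\,y^s}{|gcz+d|^{2s}}\Big(\frac{|gcz+d|}{gcz+d}\Big)^\kappa.$$

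The cusps belonging to $g$ are indexed by $cd\in(\mathbb Z/\delta)^\times$ and have width $N/(g\delta)$. They are singular exactly when $\omega$ is defined mod $N/\delta$. In that case there are $\varphi(\delta)$ pairs $(\chi_1,\chi_2)$, differing by twists mod $\delta$. Thus on $\Re s=\frac12$ these series arise from the Eisenstein series of the cusps by a unitary finite Fourier transform, and we may use them in (4.1) and Lemma 6.

Multiplying by $L(2s,\chi_1\chi_2)$ removes the coprimality condition. Poisson summation in $d$ then gives

$$\rho_E(n)=\frac{i^{-\kappa}\pi^{1/2+it}}{\Gamma(\frac{1+\kappa}2+it)}\cdot\frac1{\sqrt{N^\flat}L(1+2it,\chi_1\chi_2)}\sum_{ab=n}\chi_1(a)\frac{\mathcal G(\chi_2,b)}{\sqrt g}\Big(\frac b{ag}\Big)^{it}.\tag{4.2}$$

Here $\mathcal G(\chi_2,b)=\sum_{x\bmod g}\chi_2(x)e(bx/g)$, which satisfies $|\mathcal G(\chi_2,b)|^2\le g\cdot(g,b)$. The first factor in (4.2) has squared modulus $1/\varpi_E$.

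Write $g=g_1g_2$ with $g_i\mid N_i$. Slashing by $\sigma_0$ leaves the row $(gc,d)$ unchanged mod $N_1$ and interchanges its entries, up to sign, mod $N_2$. Substituting $z\mapsto N_2z$ then shows that $E|\sigma$ is a unimodular constant, independent of $s$, times the series with data $(g',\chi_1',\chi_2')$. Here $g'=g_1N_2/g_2$, and $\chi_1',\chi_2'$ are obtained by interchanging the $N_2$-components of $\chi_1,\chi_2$. Both $N^\flat$ and $\chi_1\chi_2$ are unchanged.

### 4.4 Summing over primes

**Proposition 7.** *Assume GRH. Let $N_1,c_0,r$ be pairwise coprime, with $r$ odd and squarefree, and let $N_2=c_0^2r$. Suppose $r$ divides the conductor of $\omega_2$. Let $\xi$ be a character mod $c_0$, and let $K$ be as in Lemma 5. Suppose that $N,H,Z^{\pm1}\le P^{O(1)}$ and that $V(p/P)=0$ for $p\mid2N$. Then*

$$\sum_p\xi(p)V\Big(\frac pP\Big)\log p\sum_{h\le H}\beta_h\sum_{N_1\mid c}\frac{\bar\omega_2(c)}cS_{\omega_1}(h^2,16p\bar c_0^{\,2};c)\,K\Big(\frac{16\pi h\sqrt p}{c_0c}\Big)$$

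$$\ll\frac{P^\varepsilon}{\sqrt Z}\Big\{(1+Z)P^{1/2}(c_0\sqrt r+H)\|\beta\|_2+\frac{P^{3/4}H^{1/2}}{N_1r\sqrt{c_0}}\sum_{h\le H}|\beta_h|\,(h,N)\Big\}.$$

*Proof.* Apply (4.1) with $m=h^2$ and $n=16rp$, and multiply by $\sqrt{N_2}$. Choose the cuspidal bases so that each $f'$ is a Hecke eigenform away from $N$. Then $\rho_{f'}(16rp)=\rho_{f'}(16r)\lambda_{f'}(p)$. By (4.2), this also holds for Eisenstein series, with

$$\lambda_{f'}(p)=\bar\chi_2'(p)p^{it}+\chi_1'(p)p^{-it}.$$

Sum over $p$ using (G1). We bound the total error by Cauchy's inequality, Lemma 5, and Lemma 6 with $L=H^2$ and with $L=16r\le16N$. It is

$$\ll P^{1/2+\varepsilon}\sqrt{N_2}\,Z^{-1/2}(1+Z)(1+H^2/N)^{1/2}\|\beta\|_2,$$

which is within the first term claimed.

The main terms $\tilde V(1\pm it)P^{1\pm it}$ remain. They occur when $\xi\bar\chi_2'$ is principal (sign $+$) or $\xi\chi_1'$ is principal (sign $-$). For each $g$ and each sign, at most one Eisenstein series qualifies. By (4.2), up to a bounded constant it contributes

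$$\frac{\sqrt{N_2}}{N^\flat}\sum_h\beta_h\sum_{\substack{ab=h^2\\a'b'=16r}}\bar\chi_1(a)\chi_1'(a')\frac{\overline{\mathcal G(\chi_2,b)}\,\mathcal G(\chi_2',b')}{\sqrt{gg'}}\int_{\mathbb R}\frac{P\,\hat K(t)\tilde V(1\pm it)\,\Theta^{\pm it}\,dt}{L(1+2it,\chi_1\chi_2)L(1-2it,\overline{\chi_1\chi_2})},$$

where $\Theta=P\big(\frac{agb'}{ba'g'}\big)^{\pm1}$.

Consider a nonzero term and a prime $\ell\mid r$. Then $\ell\,\|\,N$, the character $\omega$ is ramified at $\ell$, and $\xi$ is not.

- For the sign $+$, the character $\chi_1'$ is ramified at $\ell$. So $\ell\nmid g'a'$, while $\ell\mid g$ and $\ell\mid b'$.
- For the sign $-$, the character $\chi_2'$ is ramified at $\ell$. So $\ell\mid g'$ and $\ell\nmid g$. The Gauss sum forces $\ell\nmid b'$, so $\ell\mid a'$.

In both cases $\ell$ contributes $\ell^2$ to $(gb'/a'g')^{\pm1}$, and $(g',b')\le16$. The $N_1$-parts of $g$ and $g'$ agree. Therefore

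$$\Theta\ge\frac{Pr^2}{16h^2c_0^2},\qquad\frac{|\mathcal G(\chi_2,b)\mathcal G(\chi_2',b')|}{\sqrt{gg'}}\le4(h,N).$$

Move the contour to $\Re(\pm it)=-\frac14+\varepsilon$. By (G2) and Lemma 5, no pole is crossed and the integral is $\ll Z^{-1/2}P^{3/4+O(\varepsilon)}(Hc_0/r)^{1/2}$. Since $\sqrt{N_2}/N^\flat\ll P^\varepsilon/(N_1c_0\sqrt r)$, we obtain the second term. ∎

## 5. Square moduli

**Proposition 8.** *Assume GRH. Let $4\mid k$, let $\chi$ be a character mod $k$, and let $1\le k,H,U\le P^{2/3}$. Let $|\beta_h|\le1$ and let $F$ be a test function in three variables. Put $Z=H\sqrt P/(kU^2)$. Then*

$$\sum_{p,h,u}\beta_h\log p\,\frac{S_\chi(h^2,16p;ku^2)}{ku^2}\,e\Big(\pm\frac{8h\sqrt p}{ku^2}\Big)F\Big(\frac pP,\frac hH,\frac uU\Big)$$

$$\ll\frac{P^\varepsilon}{\sqrt Z}\Big\{(1+Z)\sqrt{PH}\Big(\frac k{\operatorname{rad}k}\sqrt U+H\Big)+P^{3/4}H^{3/2}U^{-2/3}\Big\}.$$

*Proof.* We may assume $P$ is large. Write $n=u^2$ and apply Lemma 4. With negligible error we may restrict to $|d|j^2w^2\le R:=UP^\varepsilon$. Fix such a triple $(d,j,w)$, with $(j,d)=1$.

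**Separating variables.** Put $z=16\pi h\sqrt p/(kn)$. The weight

$$F\Big(\frac pP,\frac hH,\frac{\sqrt n}U\Big)\frac U{\sqrt n}\,\Delta\Big(\frac{|d|j^2w^2}{\sqrt n}\Big)$$

is a test function of $(p/P,h/H,z/Z)$, uniformly in the triple. By Mellin inversion we may replace it by $V(p/P)V_1(z/Z)$, with $h\ll H$ and a unimodular factor absorbed in $\beta_h$. The triple then carries the weight $w/U$.

**Factoring the modulus.** Write $kjw^2=c_0N_1$, where $c_0$ is composed of primes dividing $d$ and $(N_1,d)=1$. Let $r$ be the product of the primes dividing $d$ but not $c_0$. Since $4\mid k$, the number $r$ is odd and $d\mid c_0^2r$.

The moduli that occur are $kn=c_0c$ with $N_1\mid c$ and $(c,d)=1$. For these, $\chi_d(n/jw^2)=\chi_d(N_1)\chi_d(c)$. Factor $\chi=\chi_0\omega_1$ into characters mod $c_0$ and mod $N_1$. Then

$$S_\chi(h^2,16p;c_0c)=\chi_0(c)\,\omega_1(c_0)\,S_{\chi_0}(h^2,16p\bar c^{\,2};c_0)\,S_{\omega_1}(h^2,16p\bar c_0^{\,2};c).$$

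Every prime dividing $c_0N_1r$ is at most $\max(k,R)$, and so differs from $p$. For $(x,c_0)=1$, expand

$$S_{\chi_0}(h^2,16x;c_0)=\sum_{\xi\bmod c_0}s_h(\xi)\,\xi(x).$$

Additive orthogonality gives $\sum_{x\bmod c_0}|S_{\chi_0}(h^2,16x;c_0)|^2\le16c_0\varphi(c_0)$. Hence $\sum_\xi|s_h(\xi)|^2\le16c_0$, and by Cauchy's inequality

$$\frac1{c_0}\sum_\xi|s_h(\xi)|\le4,\qquad\frac1{c_0}\sum_\xi\Big(\sum_{h\ll H}|s_h(\xi)|^2\Big)^{1/2}\ll\sqrt H.$$

For each $\xi$, apply Proposition 7 with $\bar\omega_2=\chi_d\chi_0\bar\xi^{\,2}$ and coefficients $\beta_hs_h(\xi)$. The whole sum is

$$\ll\frac{P^\varepsilon}{U\sqrt Z}\sum_{d,j,w}w\Big\{(1+Z)\sqrt{PH}\big(c_0\sqrt{|d|}+H\big)+\frac{P^{3/4}H^{3/2}}{N_1r\sqrt{c_0}}\Big\}.\tag{5.1}$$

**Summing over triples.** First, $\sum_{d,j,w}w\ll R\log R$.

For the other two sums, write $w=w_0w_1$ and $c_0=k_0w_0^2$, where $k_0$ and $w_0$ are the parts of $k$ and $w$ composed of primes dividing $d$. Rankin's trick gives

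$$\sum_{w_0\le R}\frac1{\operatorname{rad}(k_0w_0)}\ll\frac{(kR)^\varepsilon}{\operatorname{rad}k_0}.\tag{5.2}$$

Since $\operatorname{rad}(k_0w_0)\mid d$, summing over $d$ first gives

$$\sum_{d,j,w}wc_0\sqrt{|d|}\ll R^{3/2}\sum_{k_0\mid k}\ \sum_{j,w_0,w_1\le R}\frac{k_0}{j^3w_1^2\operatorname{rad}(k_0w_0)}\ll P^\varepsilon R^{3/2}\frac k{\operatorname{rad}k}.$$

Finally, $w/(N_1r\sqrt{c_0})\le1/(jw_1r)$. Given $r$ and $w_0$, there are $O(P^\varepsilon)$ choices of $d$, because $d/r$ divides $8kw_0$. Also $(\operatorname{rad}w_0)^3\le|d|w^2\le R$, so (5.2) with $k_0=1$ leaves $O(R^{1/3}P^\varepsilon)$ choices of $w_0$. Thus

$$\sum_{d,j,w}\frac w{N_1r\sqrt{c_0}}\ll P^\varepsilon R^{1/3}.$$

Inserting these three bounds in (5.1) proves the proposition. ∎

## 6. Primes represented by the principal form

In this section $D\equiv3\pmod4$ is large and need not be squarefree. The order of discriminant $-D$ has class number $h_D=\sqrt D\,L(1,\chi_{-D})/\pi$. Put

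$$\nu_D(p)=\#\{x\in\mathbb Z,\ y\ge1:\ x^2+Dy^2=4p\},$$

$$\mathcal E_D=\sum_p\nu_D(p)V(p/P)\log p-\frac1{h_D}\int V(t/P)\,dt.$$

For $p\nmid D$, and for all $p$ when $D$ is squarefree, orthogonality of ring class characters gives $\nu_D(p)=h_D^{-1}\sum_\psi\lambda_\psi(p)$. Always $\nu_D(p)\ll1$. So (G1) gives

$$\mathcal E_D\ll P^{1/2}(PD)^\varepsilon.\tag{6.1}$$

**Proposition 9.** *Assume GRH. Let $8\mid M$, $M\le X^{1/10}$ and $1\le P\le X^{5/2}$. Let $g$ be $M$-periodic and supported on $3$ mod $4$, with $|g|\le1$. Let $\gamma_g(q)$ be the mean value of $g(D)\chi_{-D}(q)$ over all integers $D$. For a test function $W$,*

$$\sum_Dg(D)W\Big(\frac DX\Big)\mathcal E_D=\sum_{q\mid M}\frac{\mu(q)\gamma_g(q)}{\varphi(q)}\,\mathcal I_q+O\Big(M^{O(1)}X^\varepsilon\big(\sqrt{XP}+PX^{-1/4}\big)\Big),$$

*where $\mathcal I_q=\iint W(D/X)V(t/P)\,\mathfrak m_q(t/D)\,t^{-1/2}\,dt\,dD$.*

*Proof.* Write $\lessapprox$ for an inequality up to a factor $O(M^{O(1)}X^\varepsilon)$. Put $Y=\sqrt{P/X}$ and $g_y(n)=1_{y^2\mid n}\,g(n/y^2)$. The first part of $\mathcal E_D$ contributes

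$$\sum_pV(p/P)\log p\sum_{y\ge1}\sum_{x\in\mathbb Z}g_y(4p-x^2)\,W\Big(\frac{4p-x^2}{Xy^2}\Big).\tag{6.2}$$

Only $y\ll Y$ occur. In Steps 1–3 we may therefore assume $P\gg X$, and then $p\nmid My$.

**Step 1: Poisson summation.** Expand $g$ into $M$ additive characters $e(bD/m)$, with $m\mid M$, $(b,m)=1$ and coefficients bounded by $1$. We have

$$1_{y^2\mid n}\,e\Big(\frac{bn}{my^2}\Big)=\frac1{y^2}\sum_{\substack{a\bmod my^2\\a\equiv b\ (m)}}e\Big(\frac{an}{my^2}\Big)=\frac1{y^2}\sum_{\substack{lvu=y\\(lv,m)=1}}\mu^2(l)\sum_{\substack{a\bmod c\\alv^2\equiv b\ (m)}}^{*}e\Big(\frac{an}c\Big),$$

where $c=mlu^2$. The second equality comes from writing $(a,my^2)=lv^2$ with $l$ squarefree.

Take $n=4p-x^2$. Poisson summation gives

$$\sum_xe\Big(\frac{-ax^2}c\Big)W\Big(\frac{4p-x^2}{Xy^2}\Big)=\frac1c\sum_{h\in\mathbb Z}G(-a,h;c)\,I(h/c).$$

Here $G(-a,h;c)=\sum_{x\bmod c}e((hx-ax^2)/c)$, and $I$ is the Fourier transform of $x\mapsto W((4p-x^2)/Xy^2)$. Both factors are even in $h$.

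Choose a smooth $\varrho$, supported in $[-\frac12,\infty)$, with $\varrho(x)+\varrho(-x)=1$. Put $\lambda=Xy^2/4p$ and $z=4\pi h\sqrt p/c$. The substitutions $x=\pm2\sqrt p\,(1-\lambda\theta)$ give

$$I(h/c)=\frac{Xy^2}{2\sqrt p}\sum_\pm e^{\pm iz}B(\lambda,\pm\lambda z),\tag{6.3}$$

$$B(\lambda,\zeta)=\int W\big(\theta(2-\lambda\theta)\big)\varrho(1-\lambda\theta)\,e^{-i\zeta\theta}d\theta.$$

On the support of the integrand, $\frac12\le2-\lambda\theta\le2$, so $\theta\asymp1$ and $\lambda\ll1$. Hence

$$(\lambda\partial_\lambda)^i(\zeta\partial_\zeta)^jB\ll_{i,j,A}(1+|\zeta|)^{-A}.\tag{6.4}$$

**Step 2: the terms $h\ne0$.** Use smooth dyadic partitions $|h|\asymp H$ and $u\asymp U$. Since $\lambda z=\pi Xhlv^2/(m\sqrt p)$, we may restrict to

$$U\ll\frac Y{lv},\qquad H\le X^\varepsilon\frac{m\sqrt P}{Xlv^2}.\tag{6.5}$$

Lift $a$ to the reduced classes mod $4c$, at the cost of the factor $\varphi(c)/\varphi(4c)$. Completing the square gives

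$$G(-a,h;c)=e\Big(\frac{\bar ah^2}{4c}\Big)\times\begin{cases}G(-a;c),&h\text{ even},\\ \tfrac12G(-a;4c)-G(-a;c),&h\text{ odd}.\end{cases}$$

By (2.1), the last factor is $\sqrt c\,\big(\frac{ml}a\big)$ times a bounded function of $a$ mod $4$, $c$ mod $4$ and $h$ mod $2$. Fix the parity of $u$. Expand this function, together with the condition $alv^2\equiv b\ (m)$, in characters of $a$ mod $4m$.

The sum over $a$ becomes a combination of $O(m)$ terms

$$\sqrt c\,S_\chi(h^2,16p;4mlu^2),\qquad\chi\bmod4ml.$$

The coefficients are bounded and independent of $p$ and $u$, and depend on $h$ only through its parity. Write the sum over odd $u$ as the sum over all $u$ minus the sum over even $u$.

By (6.3) and (6.4), we obtain sums of the form in Proposition 8, with $k\in\{4ml,16ml\}$. In particular $k/\operatorname{rad}k\le16m$. With $C=lU^2$, each sum is multiplied by a factor $\lessapprox X\sqrt{C/P}$, and $Z\asymp H\sqrt P/(mC)$. Each contribution is therefore

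$$\lessapprox XP^{-1/4}(C+H\sqrt P)(\sqrt U+H)+XCHU^{-2/3}.$$

This increases with $U$ and $H$. By (6.5), it is

$$\lessapprox\frac1{lv^2}\big(PX^{-1/4}+P^{5/4}X^{-1}+P^{7/6}X^{-2/3}\big).$$

For $P\le X^{5/2}$ the first term dominates. Summing over $l$ and $v$, the terms $h\ne0$ contribute $\lessapprox PX^{-1/4}$.

**Step 3: the terms $h=0$.** Reassembled, these contribute

$$\sum_y\sum_pV(p/P)\log p\;J(p,y)\,\delta(p,y).$$

Here $\delta(n,y)$ is $y^2$ times the mean over $x$ of $g_y(4n-x^2)$, and

$$J(t,y)=\frac X{\sqrt t}B\Big(\frac{Xy^2}{4t},0\Big)=\int W(D/X)(4t-Dy^2)_+^{-1/2}dD.$$

On $(\mathbb Z/My^2)^\times$ we have $\delta(n,y)\ll\tau(y)$. Also $\delta(nj^2,y)=\delta(n,y)$ for units $j\equiv1\ (M)$. So $\delta(\cdot,y)$ is a combination of $O(M\tau(My))$ Dirichlet characters with coefficients $O(\tau(y))$. By (G1), the contribution is

$$\sum_y\delta(y)\int V(t/P)J(t,y)\,dt$$

with error $\lessapprox XY=\sqrt{XP}$, where $\delta(y)$ is the mean of $\delta(n,y)$ over units $n$.

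To compute $\delta(y)$, integrate over $\prod_{\ell\mid My}\mathbb Z_\ell$ and substitute $n=(x^2+Dy^2)/4$. This has Jacobian $4/y^2$, so

$$\delta(y)=4\int g(D)\prod_{\ell\mid My}\frac{\operatorname{meas}\{x\in\mathbb Z_\ell:\ x^2+Dy^2\in4\mathbb Z_\ell^\times\}}{1-1/\ell}\,dD.$$

For odd $\ell$, the local factor is $1-\chi_{-Dy^2}(\ell)/(\ell-1)$. For $\ell=2$, the measure is $\frac14$ if $y$ is even and $\frac12\,1_{D\equiv3\,(8)}$ if $y$ is odd. So the factor at $2$ is half of the same expression. Thus

$$\delta(y)=2\sum_{q\mid M,\ (q,y)=1}\frac{\mu(q)\gamma_g(q)}{\varphi(q)}.$$

Now

$$t^{-1/2}\mathfrak m_q(t/D)=2\sum_{y\ge1,\ (y,q)=1}(4t-Dy^2)_+^{-1/2}-\frac{\varphi(q)}q\frac\pi{\sqrt D}.\tag{6.6}$$

So we have obtained exactly the part of the claimed main term that comes from the sum over $y$ in (6.6).

**Step 4: the term $1/h_D$.** Put $W_1(x)=W(x)/\sqrt x$. We claim that

$$\sum_D\frac{g(D)W_1(D/X)}{L(1,\chi_{-D})}=X\hat W_1(0)\sum_{q\mid M}\frac{\mu(q)\gamma_g(q)}q+O(M^{O(1)}X^\varepsilon).\tag{6.7}$$

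By (G2), we may replace $1/L(1,\chi_{-D})$ by $\sum_{q\le X^4}\mu(q)\chi_{-D}(q)/q$. Write $q=q_0q_1$ with $q_0\mid M$ and $(q_1,M)=1$. The function $g_0(D)=g(D)\chi_{-D}(q_0)$ is $M$-periodic. Poisson summation turns the sum over $D$ into

$$\frac{X\,G(1;q_1)}{Mq_1}\sum_{j\in\mathbb Z}\Big(\frac{-Mj}{q_1}\Big)\hat W_1\Big(\frac{jX}{Mq_1}\Big)\sum_{a\bmod M}g_0(q_1a)\,e(ja/M).$$

The term $j=0$ survives only for $q_1=1$, and gives the main term.

For $j\ne0$, split $q_1$ into classes mod $M$, on each of which $G(1;q_1)/\sqrt{q_1}$ is constant. By (G2) and partial summation, the range $q_1\asymp Q$, weighted by $\mu(q_1)/q_1$, contributes

$$\lessapprox\frac XQ\sum_{j\ne0}|j|^\varepsilon\Big(1+\frac{|j|X}{MQ}\Big)^{-2}\lessapprox1.$$

This proves (6.7). Multiplying it by $-\pi X^{-1/2}\int V(t/P)\,dt$ supplies the remaining part of (6.6), with error $\lessapprox PX^{-1/2}$. ∎

## 7. Proof of Theorem 3

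Put $W(x)=\Phi(x)x^{\alpha/2}$.

**The murmuration function.** The function $\Omega(y)=\int W(x)(1-xy^2)_+^{-1/2}dx$ is even, smooth and compactly supported, and

$$\int W(x)\,\mathfrak m(\xi/x)\,dx=\sum_{y\ge1}\Omega\Big(\frac y{2\sqrt\xi}\Big)-\int_0^\infty\Omega\Big(\frac y{2\sqrt\xi}\Big)dy.$$

This is $O(\sqrt\xi)$ for $\xi\le1$. By Poisson summation it is $-\frac12\int W+O(1/\xi)$ for $\xi\ge1$. Hence $\int W(x)\mathfrak m_q(\xi/x)\,dx$ is $O(\tau(q)\min(1,\sqrt\xi))$, and it also equals

$$-\tfrac12\,1_{q=1}\int W+O\big(\tau(q)\min(1,q^2/\xi)\big).$$

Since $\vartheta(q)\le1/q$ for squarefree $q$, the stated estimates for $\mathcal M_\Phi$ follow. We also get $\mathcal I_q\ll\tau(q)X\sqrt P$.

**Approximating the weights.** Let $A$ be a small power of $X$, and set

$$w(D)=1_{D\equiv3\,(4)}\,\mu^2(D)L(1,\chi_{-D})^\alpha,\qquad g_{a,n}(D)=1_{D\equiv3\,(4)}\,1_{a^2\mid D}\,\chi_{-D}(n),$$

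$$w_A=\sum_{a\le A}\ \sum_{n\le A^\alpha}\frac{\mu(a)}n\,g_{a,n}.$$

By (G2) and the identity $\mu^2(D)=\sum_{a^2\mid D}\mu(a)$,

$$\sum_{D\asymp X}|w(D)-w_A(D)|\ll X^{1+\varepsilon}A^{-1/2}.$$

Because (6.1) also holds for nonsquarefree $D$, replacing $w$ by $w_A$ in $\sum_Dw(D)W(D/X)\mathcal E_D$ costs only $O(X^{1+\varepsilon}\sqrt{P/A})$.

Apply Proposition 9 to each $g_{a,n}$, with $M=8a^2n$. For squarefree $q$, the mean $\gamma_{g_{a,n}}(q)$ vanishes unless $nq$ is a square and $(a,2nq)=1$. In that case it equals

$$\frac1{4a^2}\prod_{\ell\mid nq,\ \ell>2}(1-1/\ell).$$

Extend the sums in the main term to all $a$, and to all $n$ if $\alpha=1$. For each $q$, the omitted terms of $\sum\mu(a)n^{-1}\gamma_{g_{a,n}}(q)$ total $O((qA)^{-1/2})$. So the extension costs $O(X\sqrt{P/A})$. Call the completed sum $\gamma(q)$.

If $\alpha=0$, then $\gamma(q)=0$ for $q>1$. If $\alpha=1$, the Euler factor of $\gamma(q)$ at an odd prime $\ell$ is

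$$\frac{\ell^3+\ell^2-1}{\ell^2(\ell+1)}\quad(\ell\nmid q),\qquad\frac1{\ell+1}\quad(\ell\mid q),$$

and the factor at $2$ is halved when $q$ is even. So $\gamma(q)=\gamma(1)\vartheta(q)$. In both cases $\gamma(1)>0$.

The total error is

$$\ll X^{1+\varepsilon}\sqrt P\,\Big(A^{-1/2}+A^{O(1)}\big(X^{-1/2}+P^{1/2}X^{-5/4}\big)\Big).$$

For $P\le X^{5/2-\eta}$, we take $A$ to be a sufficiently small power of $X$ and obtain

$$\sum_Dw(D)W\Big(\frac DX\Big)\mathcal E_D=\gamma(1)\iint W\Big(\frac DX\Big)V\Big(\frac tP\Big)\mathfrak M_\alpha\Big(\frac tD\Big)\frac{dt\,dD}{\sqrt t}+O(X^{1-\delta}\sqrt P).\tag{7.1}$$

The same approximation gives

$$\sum_Dw(D)W(D/X)=\gamma(1)X\int W+O(X^{1-\delta}).\tag{7.2}$$

**Conclusion.** For $D\in\mathcal D$, applying (G1) to the trivial character gives

$$\sum_pV(p/P)\log p\sum_{\psi\ne1}\lambda_\psi(p)=h_D\mathcal E_D+O(X^\varepsilon\sqrt P).$$

Also $h_D\gg X^{1/2-\varepsilon}$ and $\Phi(D/X)h_D^\alpha=(\sqrt X/\pi)^\alpha w(D)W(D/X)$. Divide (7.1) by (7.2), replace $V(x)$ by $\sqrt x\,V(x)$, and multiply by $\sqrt P$. This proves Theorem 3. ∎

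## 8. Zeros

*Proof of Theorem 1.* Put $L=\log X$. For $\psi\ne1$ and $D\asymp X$, the explicit formula gives

$$\sum_\gamma\phi\Big(\frac{\gamma L}{2\pi}\Big)=\hat\phi(0)-\frac2L\sum_p\frac{\lambda_\psi(p)\log p}{\sqrt p}\hat\phi\Big(\frac{\log p}L\Big)-\frac2L\sum_p\frac{b_\psi(p)\log p}p\hat\phi\Big(\frac{2\log p}L\Big)+O\Big(\frac1L\Big).$$

Here $b_\psi(p)$ is the sum of the squares of the local roots. Checking split, inert and ramified primes shows that

$$b_\psi(p)=1+\lambda_{\psi^2}(p)-\chi_{-D}(p)-1_{p\mid D}.$$

The constant $1$ contributes $-\frac12\phi(0)+O(1/L)$.

If $\psi^2\ne1$, GRH bounds the sums of $\lambda_{\psi^2}(p)\log p$ and $\chi_{-D}(p)\log p$ over $p\le x$ by $O(\sqrt x\log^2(xX))$. Use this for $x>L^5$ and trivial bounds below. The remaining terms then contribute $O((\log L)/L)$. There are at most $\tau(D)$ characters with $\psi^2=1$. For each of them these terms contribute $O(1)$, which is negligible on average.

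Apply Theorem 3 to the first prime sum, using a smooth dyadic partition. The cutoff functions have uniformly bounded derivatives. The average of this term is

$$-\frac2L\int_1^\infty\mathcal M_\Phi(t/X)\,\hat\phi\Big(\frac{\log t}L\Big)\frac{dt}t+O\Big(\frac1L\Big)=\int_1^\infty\hat\phi(u)\,du+O\Big(\frac1L\Big),$$

because $\int_0^\infty|\mathcal M_\Phi(\xi)+\frac12\,1_{\xi>1}|\,d\xi/\xi<\infty$. The main terms add up to

$$\hat\phi(0)-\frac12\int_{-1}^1\hat\phi(u)\,du,$$

which equals the integral in Theorem 1. ∎

*Proof of Corollary 2.* Take $\alpha=1$ and $\phi=\hat b^{\,2}\ge0$, where $b\in C_c^\infty(-\frac54,\frac54)$ is real and even. As $b$ tends in $L^2$ to the indicator of this interval, $\hat\phi(u)\to(\frac52-|u|)_+$ uniformly. So $\phi(0)\to\frac{25}4$, and the main term in Theorem 1 tends to $\frac12$. Therefore

$$\limsup_{X\to\infty}\big\langle\operatorname{ord}_{s=1/2}L(s,\psi)\big\rangle_X\le\frac2{25}.$$

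The order of vanishing is even, so the weighted proportion that vanishes is at most $\frac1{25}+o(1)$. To pass to the sharp cutoff, let $\Phi$ be a close smooth majorant of $1_{[\epsilon,1]}$. By (7.2), the pairs with $D\le\epsilon X$ form a proportion $O(\epsilon^{3/2})$, and the trivial characters form a proportion $o(1)$. Letting $\epsilon\to0$ completes the proof. ∎

## References

- [BCL] S. Baluyot, V. Chandee, X. Li, *Low-lying zeros of a large orthogonal family of automorphic L-functions*, arXiv preprint (2023).
- [BM] V. Blomer, D. Milićević, *Kloosterman sums in residue classes*, J. Eur. Math. Soc. 17 (2015).
- [DFI] W. Duke, J. Friedlander, H. Iwaniec, *The subconvexity problem for Artin L-functions*, Invent. Math. 149 (2002).
- [DPR] S. Drappeau, K. Pratt, M. Radziwiłł, *One-level density estimates for Dirichlet L-functions with extended support*, Algebra Number Theory 17 (2023).
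- [Dr] S. Drappeau, *Sums of Kloosterman sums in arithmetic progressions, and the error term in the dispersion method*, Proc. London Math. Soc. 114 (2017).
- [FI] É. Fouvry, H. Iwaniec, *Low-lying zeros of dihedral L-functions*, Duke Math. J. 116 (2003).
- [IK] H. Iwaniec, E. Kowalski, *Analytic Number Theory*, AMS, 2004.
- [Iw] H. Iwaniec, *Spectral Methods of Automorphic Forms*, 2nd ed., AMS, 2002.
- [Ki] H. Kim, *Functoriality for the exterior square of GL₄ and the symmetric fourth of GL₂*, Appendix 2 by H. Kim and P. Sarnak, J. Amer. Math. Soc. 16 (2003).
- [KS] N. Katz, P. Sarnak, *Zeroes of zeta functions and symmetry*, Bull. Amer. Math. Soc. 36 (1999).
- [Mi] T. Miyake, *Modular Forms*, Springer, 1989.
- [OS] A. Özlük, C. Snyder, *On the distribution of the nontrivial zeros of quadratic L-functions close to the real axis*, Acta Arith. 91 (1999).
- [SY] K. Soundararajan, M. Young, *The prime geodesic theorem*, J. reine angew. Math. 676 (2013).
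- [Ve] A. Venkatesh, *"Beyond endoscopy" and special forms on GL(2)*, J. reine angew. Math. 577 (2004).
- [Wa] Z. Wang, *Murmurations of Hecke L-functions of imaginary quadratic fields*, arXiv:2503.17967.
- [Yo] M. Young, *Explicit calculations with Eisenstein series*, J. Number Theory 199 (2019).
- [Za] D. Zagier, *Modular forms whose Fourier coefficients involve zeta-functions of quadratic fields*, Lecture Notes in Math. 627, Springer, 1977.
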